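\documentclass[11pt,reqno]{amsart}
\usepackage[hmargin=3cm,vmargin=3.3cm]{geometry}
\usepackage{amssymb}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\DD}{\mathbb D}
\newcommand{\Sp}{\mathbb S^2}
\newcommand{\bn}{\mathbf n}
\newcommand{\bU}{\mathbf U}
\newcommand{\sN}{\mathsf N}
\newcommand{\sB}{\mathsf B}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\langle}
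\newcommand{\ra}{\rangle}
\DeclareMathOperator{\DV}{div}

\begin{document}
\title[Multi-solitons for wave maps]
{Existence of multi-solitons with any profiles and speeds\\ for wave maps into the two-sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For the energy critical wave maps equation from $\RR^{1+2}$ to $\Sp$, we construct solutions which split, as $t\to+\infty$, into finitely many traveling harmonic maps and a free wave. The harmonic maps are arbitrary, with a common value at infinity, their speeds are arbitrary and distinct, and the free wave can be prescribed in a dense subset of the energy space.

The free wave can be taken to be zero under an explicit balance condition. This yields pure multi-solitons with any distinct speeds when the harmonic maps decay like $|x|^{-2}$, and an example of a pure multi-soliton made of harmonic maps of degree one.
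\end{abstract}

\maketitle

\section{Introduction}

This paper is about the wave maps equation
\begin{equation}\label{eq:WM}
\partial_t^2u-\Delta u=\big(|\nabla u|^2-|\partial_tu|^2\big)u,
\qquad u(t,x)\in\Sp\subset\RR^3,\quad x\in\RR^2,
\end{equation}
with no symmetry assumption. Write $\partial=(\partial_t,\nabla)$. The energy $\frac12\int|\partial u|^2$ is conserved and invariant under scaling. The Cauchy theory at this critical regularity is due to Tao \cite{Tao} and Tataru \cite{Tat}. By a \emph{finite energy wave map} on an interval, we mean a map $u$ such that, on each compact subinterval $I$, there are smooth solutions $u_n$ of \eqref{eq:WM} with $u_n\to u$ in $C(I,L^2_{\rm loc})$ and $\partial u_n\to\partial u$ in $C(I,L^2)$. Such a map solves \eqref{eq:WM} in the sense of distributions.

The stationary solutions of finite energy are the harmonic maps. Identify $\RR^2$ with $\CC$ and $\RR^3$ with $\CC\times\RR$, and set
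\[
\Pi(w)=\frac{(w,\,1-|w|^2/4)}{1+|w|^2/4},\qquad \bn=\Pi(0)=(0,1).
\]
It is classical that the harmonic maps which tend to $\bn$ at infinity are the maps $Q=\Pi\circ P$, where $P$ is a rational function of $x$, or of $\bar x$, which vanishes at infinity. Hence
\begin{equation}\label{eq:dip}
P(x)=\frac ax+O(|x|^{-2})\quad\mbox{or}\quad P(x)=\frac a{\bar x}+O(|x|^{-2})
\end{equation}
for some $a\in\CC$, called the \emph{dipole moment} of $Q$.

A \emph{configuration} is a family of nonconstant harmonic maps $Q_k=\Pi\circ P_k$ as above, $1\le k\le K$, together with pairwise distinct speeds $\ell_k\in\RR^2$, $|\ell_k|<1$. The scales and the positions are part of the choice of the $P_k$. Let $\gamma_k=(1-|\ell_k|^2)^{-1/2}$, and let $\Gamma_k$ be the linear map equal to $\gamma_k\,\mathrm{Id}$ on $\RR\ell_k$ and to the identity on $\ell_k^\perp$. By Lorentz invariance, the \emph{solitons}
\[
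U_k(t,x)=Q_k(z_k),\qquad z_k=\Gamma_k(x-\ell_kt),
\]
solve \eqref{eq:WM}. Let $a_k$ be the dipole moment of $Q_k$, and let $W_k^0$ be $a_k/z_k$ or $a_k/\bar z_k$, according to the two cases in \eqref{eq:dip}. We set
\begin{equation}\label{eq:ck}
c_k=\sum_{m\neq k}\big(\nabla W_m^0+\ell_k\,\partial_tW_m^0\big)(1,\ell_k)\in\CC^2,
\end{equation}
and we call the configuration \emph{balanced} if $c_1=\dots=c_K=0$.

\medbreak

Our main result is that every configuration occurs as the large time behavior of a wave map.

\begin{theorem}[Multi-solitons with any profiles and speeds]\label{th:1}
Fix any configuration. There is a set $\cV$ of complex-valued finite energy solutions of $\partial_t^2v-\Delta v=0$ with the following properties.
\begin{enumerate}
\item For each $v\in\cV$, there exist $T_0,C>0$ and a finite energy wave map $u$ on $[T_0,+\infty)$ such that, for all $t\ge T_0$,
\begin{equation}\label{eq:main}
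\Big\|\partial u(t)-\sum_{k=1}^K\partial U_k(t)-(\partial v(t),0)\Big\|_{L^2(\RR^2)}\le Ct^{-\frac12}.
\end{equation}
\item The set $\cV$ is dense, for the energy norm, in the space of finite energy free waves. In particular, the radiation $v$ can have arbitrarily small energy.
\item If the configuration is balanced, then $0\in\cV$. This holds for all distinct speeds if $|Q_k(x)-\bn|=O(|x|^{-2})$ for every $k$.
\end{enumerate}
\end{theorem}

The set $\cV$ is explicit; see \S\ref{s:rad}. When $v=0$, the solution $u$ is called a \emph{pure} multi-soliton. For instance, (3) applies to $P_k(x)=\lambda_k(x-y_k)^{-d_k}$ and to the complex conjugates of these functions, for any $d_k\geq2$, $\lambda_k\in\CC^*$ and $y_k\in\CC$.

\medskip

The solutions of \eqref{eq:WM} which are well understood for large time are mostly equivariant, and then all the harmonic maps sit at the origin.
\begin{itemize}
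\item In the equivariant classes, soliton resolution is proved in \cite{DKMM,JL}. Solutions with several concentric bubbles are constructed in \cite{Je,HK,KP}, and solutions with one bubble driven by radiation in \cite{Pi}. The question of which radiations can occur is discussed in \cite{JYZ}.
\item Without symmetry, traveling harmonic maps appear along sequences of times in the results of \cite{ST,Gr}, and they describe blow-up near the threshold energy \cite{DJKM}. These results do not provide examples with several solitons.
\end{itemize}
To our knowledge, Theorem \ref{th:1} gives the first solutions of \eqref{eq:WM} which contain, as $t\to+\infty$, two or more solitons in relative motion. The explicit multi-solitons of \cite{Wa} concern a modified, integrable equation.

For the energy critical semilinear wave equation in dimension $5$, multi-solitons were obtained in \cite{MM16,Yu} under restrictions on the speeds. Martel and Merle removed these restrictions in \cite{MM25}; see \cite{MM26} for a classification result and \cite{Ka} for dimension $3$. The central idea of our proof is taken from \cite{MM25}. It is to run the energy method with the scaling vector field, deformed near each soliton, by a slowly varying cut-off, into the translation which fixes that soliton.

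In the present setting there are three further difficulties. The solitons may decay only like $|x|^{-1}$. The linearized operator has a large kernel, part of which is not in $L^2$. Finally, the nonlinearity contains derivatives, and the energy does not control the $L^\infty$ norm. We explain in \S\ref{s:heur} how these are handled. No modulation is used.

\medbreak

Harmonic maps of degree one always have a nonzero dipole moment. They can nevertheless form a balanced configuration.

\begin{corollary}[A pure multi-soliton with solitons of degree one]\label{co:1}
There exists a pure multi-soliton of \eqref{eq:WM} made of $19$ harmonic maps of degree one, whose speeds are the vertices of a regular polygon.
\end{corollary}

\begin{remark}
We do not claim that balance is necessary for the existence of a pure multi-soliton. In particular, two solitons of degree one are never balanced, and for them we only obtain solutions with arbitrarily small radiation. Uniqueness and higher regularity of $u$ are not studied here.
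\end{remark}

\begin{remark}
Several other ideas come from earlier works. Kadar \cite{Ka} cancels the leading interaction of slowly decaying solitons either by a condition on the speeds or by a well chosen radiation, and we do the same. The backward construction by compactness goes back to \cite{Me,Ma}. Struwe \cite{St} compared two wave maps by a pure energy argument. Multipliers of the form $f(t^2-|x|^2)(t\partial_t+x\cdot\nabla)$ are standard for wave maps; see \cite{ST}. We also use the Bogomol'nyi identity \cite{BP} and the ghost weight of Alinhac \cite{Al}.
\end{remark}

\subsection*{Notation}
We write $x=re^{i\vartheta}$, $\la s\ra=(1+|s|^2)^{1/2}$, $\Box=\partial_t^2-\Delta$ and $\DD_R=\{|x|<R\}$. The symbol $\DV$ is the divergence in $(t,x)$. We use the vector fields
\[
S=t\partial_t+x\cdot\nabla,\quad G=\nabla+\frac xr\partial_t,\quad
A_k=\partial_t+\ell_k\cdot\nabla,\quad D_k=\nabla+\ell_k\partial_t,
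\]
and, for $r<t$,
\[
H=\Big(t\partial_r+r\partial_t,\ \frac\tau r\partial_\vartheta\Big),\qquad \tau=\sqrt{t^2-r^2}.
\]
The null form is $\sN(f,g)=\sum_j\partial_jf\,\partial_jg-\partial_tf\,\partial_tg$, with the product suited to the values of $f$ and $g$. One checks directly that
\begin{gather}
|\sN(f,g)|\lesssim|Gf||\partial g|+|\partial f||Gg|,\label{eq:N1}\\
\sN(f,g)=\Gamma_kD_kf\cdot\Gamma_kD_kg-\gamma_k^2A_kf\,A_kg,\label{eq:N2}\\
\tau^2\sN(f,g)=Hf\cdot Hg-Sf\,Sg,\qquad |Sf|+|Hf|\lesssim(t-r)|\partial f|+t|Gf|.\label{eq:N3}
\end{gather}
We set
\[
b=(t+r)^{-\frac12}\la t-r\ra^{-\frac12},\qquad
\sigma=\frac1{10}\min\big(1-|\ell_k|,\ |\ell_k-\ell_m|\ ;\ 1\le k\le K,\ m\neq k\big).
\]
The ellipses $B_k(t)=\{x:|z_k|<2\sigma t\}$ are disjoint and contained in $\{r<(1-8\sigma)t\}$.

Three parameters will be fixed, in this order: $\kappa>0$ small, $\alpha>0$ small, and $T_0$ large. We always assume $t\ge T_0$. The constants $c,C>0$ and those implicit in $\lesssim$ depend only on the configuration and on $v$. A subscript $\alpha$ allows dependence on $\kappa$ and $\alpha$, but never on $T_0$.

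\section{Soliton interactions}

\subsection{Admissible radiations}\label{s:rad}
Let $W_k=P_k(z_k)$, so that $U_k=\Pi(W_k)$. Since $P_k$ is harmonic, $\Box W_k=0$ away from the poles. Moreover, $|\partial^jW_k|\lesssim|z_k|^{-1-j}$ for large $|z_k|$. By \eqref{eq:dip} and homogeneity,
\begin{equation}\label{eq:ck2}
\sum_{m\ne k}(D_kW_m)(t,\ell_kt)=c_kt^{-2}+O(t^{-3}).
\end{equation}
We define $\cV$ as the set of smooth complex-valued solutions of $\Box v=0$ such that, for $t\geq1$,
\begin{gather}
|\partial^jv|\lesssim b\,\la t-r\ra^{-j}\quad(j=0,1,2),\qquad |Gv|\lesssim b\,(t+r)^{-1},\label{eq:V1}\\
(D_kv)(t,\ell_kt)=-c_kt^{-2}+O(t^{-3})\quad(k=1,\dots,K).\label{eq:V2}
\end{gather}
These waves have finite energy by \eqref{eq:V1}. Part (3) of Theorem \ref{th:1} is clear from the definition. The next lemma is part (2).

\begin{lemma}\label{le:dense}
The set $\cV$ is dense in the space of finite energy free waves.
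\end{lemma}

\begin{proof}
\emph{A class of waves satisfying \eqref{eq:V1}.}
Consider $v=\int e^{i(\pm t|\xi|-x\cdot\xi)}m(\xi)\,d\xi$. If $m\in C_c^\infty(\RR^2\setminus\{0\})$, stationary phase gives $|v|\lesssim\la t+r\ra^{-1/2}\la t-r\ra^{-10}$ for $t\ge0$. The same bound holds after applying any of the fields $\partial$, $S$, $\partial_\vartheta$, $t\partial_j+x_j\partial_t$, since they preserve this class of waves. It therefore holds for $(t+r)|Gv|$. Sums of two such waves, one for each sign, form a dense subspace $\cV_0$ of the energy space. Its elements satisfy \eqref{eq:V1} and $|\partial v(t,\ell_kt)|\lesssim t^{-3}$.

Suppose more generally that $|\partial_\xi^\beta m|\lesssim_\beta|\xi|^{-1-|\beta|}\la\xi\ra^{-10}$ for all $\beta$. A dyadic decomposition gives
\[
v(t,x)=\sum_{\lambda\in2^{\mathbb Z}}\lambda\la\lambda\ra^{-10}v_\lambda(\lambda t,\lambda x),
\]
where the $v_\lambda$ satisfy the previous bounds uniformly. Since
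\[
\sum_\lambda\lambda^{\frac12+j}\la\lambda\ra^{-10}\la\lambda(t-r)\ra^{-10}\lesssim\la t-r\ra^{-\frac12-j}\qquad(j=0,1,2),
\]
the wave $v$ still satisfies \eqref{eq:V1}.

\smallskip
\emph{Interpolation of the $c_k$.}
As $\cV+\cV_0\subset\cV$, it remains to find one element of $\cV$. Let $h(\zeta)=h_1(\zeta)+h_2(\bar\zeta)$, where $h_1,h_2$ are complex polynomials, and set
\[
v(t,x)=\frac1{2\pi}\int_{|\omega|=1}\frac{h(\omega)\,|d\omega|}{t+i-x\cdot\omega}
=\frac1{2\pi i}\int_{\RR^2}e^{i(t|\xi|-x\cdot\xi)}e^{-|\xi|}\,h\Big(\frac\xi{|\xi|}\Big)\frac{d\xi}{|\xi|}.
\]
This wave satisfies \eqref{eq:V1} by the first step. For $r<t$, let
\begin{equation}\label{eq:zeta}
\zeta=\frac x{t+\tau}\in\DD_1,\qquad \zeta_k=\zeta(1,\ell_k).
\end{equation}
Then $\tau/(t-x\cdot\omega)=(1-|\zeta|^2)/|\omega-\zeta|^2$ is the Poisson kernel. Hence, on the line $x=\ell_kt$,
\[
D_kv=D_k\big(\tau^{-1}h(\zeta)\big)+O(t^{-3}).
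\]
On this line, the two components of $D_k$ form a basis of the tangent plane to the hyperboloid $\{\tau=\mathrm{const}\}$, and $\zeta$ is a chart of this hyperboloid. So $t^2D_k(\tau^{-1}h(\zeta))$ is the image of $(h_1'(\zeta_k),h_2'(\bar\zeta_k))$ under an invertible linear map of $\CC^2$ which does not depend on $t$. The points $\zeta_k$ are distinct, so Lagrange interpolation provides $h_1,h_2$ such that \eqref{eq:V2} holds.
\end{proof}

\subsection{Approximate multi-soliton}
From now on, $v\in\cV$ is fixed. Let $\varphi$ be a smooth function equal to $1$ on $\DD_1$ and compactly supported in $\DD_2$. Set
\[
\varphi_k=\varphi\Big(\frac{z_k}{\sigma t}\Big),\qquad
\bU=\Pi\Big(\sum_k\varphi_kW_k\Big),\qquad V=v+\sum_k(1-\varphi_k)W_k .
\]
For $T_0$ large, $\bU$ and $V$ are smooth. We have $\bU=U_k$ for $|z_k|\le\sigma t$, and $\bU=\bn$ outside $\bigcup_kB_k$. On the support of $1-\varphi_k$ we have $|z_k|\gtrsim t+r$, so $V$ satisfies the bounds \eqref{eq:V1}. Moreover, on $B_k$,
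\begin{equation}\label{eq:near}
|\partial^j(\bU-\bn)|\lesssim\la z_k\ra^{-1-j},\qquad|\partial^jV|\lesssim t^{-1-j}\quad(j\le2),\qquad
|D_kV|\lesssim t^{-3}\la z_k\ra .
\end{equation}
The last bound holds at $x=\ell_kt$ by \eqref{eq:ck2} and \eqref{eq:V2}, and then on $B_k$ by the mean value theorem. Finally, $\Box V=0$, except on the annuli $\sigma t\le|z_k|\le2\sigma t$, where $\Box V=-\Box(\varphi_kW_k)$.

We let the field $V$ act on $\bU$ through a rotation of the target. For $w\in\CC$, let $J(w)$ be the antisymmetric matrix defined by
\[
J(w)\xi=(\bn\cdot\xi)\,(w,0)-((w,0)\cdot\xi)\,\bn .
\]
Set $\cR=\exp J(V)\in SO(3)$. The approximate multi-soliton is $\cR\bU$.

\begin{lemma}\label{le:app}
We have $\|\partial(\cR\bU)-\sum_k\partial U_k-(\partial v,0)\|_{L^2}\lesssim t^{-1/2}$.
\end{lemma}

\begin{proof}
Since $|V|\lesssim t^{-1/2}$ and $J(w)\bn=(w,0)$,
\[
|\partial(\cR\bU)-\partial\bU-(\partial V,0)|\lesssim t^{-\frac12}(|\partial\bU|+|\partial V|)+|\partial V||\bU-\bn|.
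\]
The functions $\partial\bU$ and $\partial V$ are bounded in $L^2$. The three functions $|\partial V||\bU-\bn|$, $\partial V-\partial v$ and $\partial\bU-\sum_k\partial U_k$ are $O((t+r)^{-2})$, hence $O(t^{-1})$ in $L^2$.
\end{proof}

\subsection{Equation of the remainder}
Let $u$ be a smooth solution of \eqref{eq:WM} with finite energy on an interval $I\subset[T_0,+\infty)$. We define $\ep$ and $\nu$ by
\[
u=\cR(\bU+\ep),\qquad \nu=\sN(\bU,\bU).
\]
Both $\bU$ and $\bU+\ep$ take values in $\Sp$. Thus $|\ep|\le2$ and, for any vector field $X$,
\begin{equation}\label{eq:tan}
(\bU+\ep)\cdot X\ep=-\ep\cdot X\bU .
\end{equation}

\begin{lemma}\label{le:eq}
There are a scalar function $\lambda$ and a vector function $F$ such that
\begin{equation}\label{eq:ep}
\Box\ep-\nu\ep=\lambda(\bU+\ep)+F,
\end{equation}
with the following bounds.
\begin{itemize}
\item On $B_k$, $|\lambda|\lesssim|\partial\ep|^2+\la z_k\ra^{-4}$ and
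\begin{equation}\label{eq:F1}
|F|\lesssim t^{-2}|A_k\ep|+t^{-3}\big(\la z_k\ra|\partial\ep|+|\ep|+\la z_k\ra^{-1}\big).
\end{equation}
\item Outside $\bigcup_kB_k$,
\begin{equation}\label{eq:F2}
|F|\lesssim|\sN(\cR,\ep)|+b^4|\ep|+b^5 .
\end{equation}
\end{itemize}
\end{lemma}

\begin{proof}
Let $M=\cR^{-1}\Box\cR$. Inserting $u=\cR(\bU+\ep)$ in $\Box u=\sN(u,u)u$, we find \eqref{eq:ep} with $\lambda=\sN(u,u)-\nu$ and
\[
F=2\cR^{-1}\sN(\cR,\ep)-M\ep-E,\qquad
E=\Box\bU-\nu\bU-2\cR^{-1}\sN(\cR,\bU)+M\bU .
\]
By \eqref{eq:N1} and \eqref{eq:V1}, the null form of any two real components of $V$ is $O(b^4)$. The chain rule then gives $|M|\lesssim|\Box V|+b^4$.

On $B_k$, the bound on $\lambda$ follows from \eqref{eq:near}. By \eqref{eq:N2} and \eqref{eq:near}, for any $f$,
\[
|\sN(\cR,f)|\lesssim t^{-2}|A_kf|+t^{-3}\la z_k\ra|\partial f|,\qquad |M|\lesssim t^{-3}.
\]
So \eqref{eq:F1} reduces to $|E|\lesssim t^{-3}\la z_k\ra^{-1}$. For $|z_k|<\sigma t$, this bound holds because $\Box\bU=\nu\bU$, $A_k\bU=0$ and $|M|\lesssim t^{-4}$. For $\sigma t\le|z_k|<2\sigma t$, the terms $\nu$ and $\sN(\cR,\bU)$ are $O(t^{-4})$, while
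\[
\Box\bU=(\Box(\varphi_kW_k),0)+O(t^{-4}),\qquad M\bU=(\Box V,0)+O(t^{-4}).
\]
The two main terms cancel, so $|E|\lesssim t^{-4}$.

Outside $\bigcup_kB_k$, we have $\Box V=0$, $|M|\lesssim b^4$ and $E=\cR^{-1}\Box(\cR\bn)$. Here
\[
\cR\bn=\Big(\frac{\sin|V|}{|V|}V,\ \cos|V|\Big).
\]
The first component is $V$ plus terms of order at least three, so its d'Alembertian is $O(b^5)$. Since $\cR^{-1}=\mathrm{Id}+O(b)$, we get $E=E_3\bn+O(b^5)$ with a scalar $E_3=O(b^4)$. We write $E_3\bn=E_3(\bU+\ep)-E_3\ep$ and, in this region, we move the first term from $F$ to $\lambda(\bU+\ep)$. This gives \eqref{eq:F2}.
\end{proof}

\subsection{Bootstrap estimate}
The only a priori bound on $\ep$ that we need is
\begin{equation}\label{eq:BS}
\cM(t):=\int_{r<t}|\ep|^2\le t^{-1}\qquad\mbox{for all }t\in I.
\end{equation}
It is assumed in \S\S\ref{s:fun}--\ref{s:ext}.

\section{Energy estimates}

\subsection{Minimality of harmonic maps on large disks}
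A harmonic map minimizes the Dirichlet energy in its homotopy class. We need a local version of this fact, with no boundary condition. It is essential below that the constant $\eta$ can be taken small.

\begin{proposition}\label{pr:min}
Let $Q$ be a harmonic map of finite energy which tends to $\bn$ at infinity, and let $\eta>0$. There exist $R_0,\eta_0>0$ with the following property. If $R\ge R_0$, if $Q+\ep:\overline{\DD_R}\to\Sp$ is smooth and if $\|\ep\|_{L^2(\DD_R)}\le\eta_0$, then
\[
\int_{\DD_R}\big(|\nabla\ep|^2-|\nabla Q|^2|\ep|^2\big)\ge-\frac\eta{R^2}\int_{\DD_R}|\ep|^2 .
\]
\end{proposition}

\begin{proof}
In this proof, constants without subscript depend only on $Q$. It is enough to treat small $\eta$ and to obtain the inequality with $C\eta$ in place of $\eta$. Throughout, $R_0$ is large and $\eta_0$ is small, depending on $\eta$. For $u$ with values in $\Sp$, set
\[
\sB(u)=\partial_1u+u\times\partial_2u,\qquad j(u)=u\cdot(\partial_1u\times\partial_2u).
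\]
Then $|\nabla u|^2=|\sB(u)|^2+2j(u)$. After the reflection $x\mapsto\bar x$ if needed, we have $\sB(Q)=0$. In polar coordinates, this reads $r\partial_rQ=-Q\times\partial_\vartheta Q$.

Let $u=Q+\ep$. For $\rho\in[R/2,R]$, let $f(\vartheta)=\ep(\rho e^{i\vartheta})$ and
\begin{gather*}
\Phi(\rho)=\int_{\DD_\rho}\big(|\nabla\ep|^2-|\nabla Q|^2|\ep|^2\big),\qquad m=\rho^{-1}\|\ep\|_{L^2(\DD_\rho)},\\
p=\|f\|_{L^2(0,2\pi)},\qquad q=\|f'\|_{L^2(0,2\pi)},\qquad \Sigma=p^2+p^{\frac12}q^{\frac32}.
\end{gather*}
Note that $pq\le\Sigma$ and $\|f\|_{L^\infty}^2\lesssim\Sigma$. We claim that
\begin{equation}\label{eq:claim}
\Phi(\rho)\ge-C\eta\,(\Sigma+m^2).
\end{equation}
To prove this, we may assume that $\Phi(\rho)\le-\eta\Sigma$. Since $\nabla Q$ is bounded, this implies
\begin{equation}\label{eq:small}
\|\nabla\ep\|_{L^2(\DD_\rho)}^2+\eta\Sigma\lesssim\eta_0^2,\qquad\mbox{and so}\qquad\|f\|_{L^\infty}\le\eta .
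\end{equation}

\emph{Reduction to a boundary term.}
We integrate by parts, using $-\Delta Q=|\nabla Q|^2Q$ and $2Q\cdot\ep=-|\ep|^2$. This gives
\begin{equation}\label{eq:bog}
\begin{aligned}
\Phi(\rho)&=\int_{\DD_\rho}\big(|\nabla u|^2-|\nabla Q|^2\big)-2\int_0^{2\pi}f\cdot\rho\,\partial_rQ\,d\vartheta\\
&=\int_{\DD_\rho}|\sB(u)|^2+2\int_{\DD_\rho}\big(j(u)-j(Q)\big)-2\int_0^{2\pi}f\cdot\rho\,\partial_rQ\,d\vartheta .
\end{aligned}
\end{equation}
On the circle $r=\rho$, the homotopy $u_s=(Q+sf)/|Q+sf|$, $s\in[0,1]$, joins $Q$ to $u$. It sweeps the signed area
\[
\cA=\int_0^1\!\!\int_0^{2\pi}u_s\cdot(\partial_su_s\times\partial_\vartheta u_s)\,d\vartheta\,ds
=\int_0^1\!\!\int_0^{2\pi}\frac{Q\cdot\big(f\times(\partial_\vartheta Q+sf')\big)}{(1-s(1-s)|f|^2)^{3/2}}\,d\vartheta\,ds .
\]
Gluing $u|_{\DD_\rho}$ and $Q|_{\DD_\rho}$ along this homotopy yields a Lipschitz map from a sphere to $\Sp$. Hence $\int_{\DD_\rho}(j(u)-j(Q))-\cA\in4\pi\mathbb Z$. By \eqref{eq:small}, the integral is $O(\eta_0)$, and $|\cA|\lesssim p+pq$ is small as well. The two quantities are therefore equal.

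Now $Q\cdot(f\times\partial_\vartheta Q)=f\cdot\rho\,\partial_rQ$, so the terms of \eqref{eq:bog} which are linear in $f$ cancel. Using $|Q-\bn|\lesssim\rho^{-1}\le\eta$ on the circle and \eqref{eq:small}, we obtain
\[
\Phi(\rho)=\int_{\DD_\rho}|\sB(u)|^2+\int_0^{2\pi}\bn\cdot(f\times f')\,d\vartheta+O(\eta\Sigma).
\]
Let $g=\ep_1+i\ep_2$ and expand $g(\rho e^{i\vartheta})=\sum_ng_ne^{in\vartheta}$. The last integral is $2\pi\sum_nn|g_n|^2$. Fix an integer $n_0\ge\eta^{-2}$. By H\"older's inequality,
\[
\sum_{n>n_0}n|g_{-n}|^2\le\eta\sum_n|n|^{\frac32}|g_n|^2\lesssim\eta\,p^{\frac12}q^{\frac32}.
\]
Thus
\begin{equation}\label{eq:low}
\Phi(\rho)\ge\int_{\DD_\rho}|\sB(u)|^2-2\pi\sum_{n=1}^{n_0}n|g_{-n}|^2-C\eta\Sigma .
\end{equation}

\emph{Estimate of the low modes.}
A point has zero capacity in the plane. So there is a smooth function $\chi:\overline{\DD_1}\to[0,1]$, equal to $0$ near the origin and to $1$ on the unit circle, such that $\|\nabla\chi\|_{L^2}\le\eta/n_0$. For $1\le n\le n_0$, set
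\[
\phi_n(x)=\sqrt{n/\pi}\,\rho^{-n}x^{n-1}\chi(x/\rho),\qquad
\mathsf b_n=\int_{\DD_\rho}\big(\sB(u)_1+i\sB(u)_2\big)\phi_n .
\]
The functions $\sqrt{n/\pi}\,\rho^{-n}x^{n-1}$ are orthonormal in $L^2(\DD_\rho)$. By Bessel's inequality,
\begin{equation}\label{eq:bessel}
\sum_{n=1}^{n_0}|\mathsf b_n|^2\le\int_{\DD_\rho}|\sB(u)|^2 .
\end{equation}
Since $\sB(Q)=0$, we can split
\[
\sB(u)=\big[\partial_1\ep+\bn\times\partial_2\ep\big]+\big[(Q-\bn)\times\partial_2\ep+\ep\times\partial_2Q\big]+\ep\times\partial_2\ep .
\]
As $x^{n-1}$ is holomorphic, the contribution of the first bracket to $\mathsf b_n$ is
\[
\int_{\DD_\rho}\phi_n(\partial_1+i\partial_2)g=2\sqrt{\pi n}\,g_{-n}+O\big(n_0^{1/2}\,m\,\|\nabla\chi\|_{L^2}\big).
\]
On the support of $\phi_n$, the quantities $|Q-\bn|$, $\rho|\nabla Q|$, $|\phi_n|$ and $\rho|\nabla\phi_n|$ are at most $C_\eta\rho^{-1}$. After one integration by parts, the second bracket thus contributes at most $C_\eta\rho^{-1}(m+p)$. By \eqref{eq:small}, the last term contributes at most $Cn_0^{1/2}\eta_0m$. For $R_0$ large and $\eta_0$ small, we conclude that
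\[
\big|2\sqrt{\pi n}\,g_{-n}-\mathsf b_n\big|\lesssim\eta\,n_0^{-\frac12}(m+p).
\]
It follows that $4\pi n|g_{-n}|^2\le2|\mathsf b_n|^2+C\eta^2n_0^{-1}(m^2+p^2)$. We sum over $n$ and use \eqref{eq:low} and \eqref{eq:bessel}. This proves \eqref{eq:claim}.

\smallskip
\emph{Averaging over the radius.}
Let $\varpi(\rho)=(2\rho/R-1)_+^4$, so that $\varpi(R)=1$ and $\varpi'=8R^{-1}\varpi^{3/4}$. By Young's inequality, $\varpi'\Sigma\lesssim R^{-1}(p^2+\varpi q^2)$. Fubini's theorem and \eqref{eq:claim} give
\begin{align*}
\Phi(R)&=\int_{R/2}^R\varpi'(\rho)\Phi(\rho)\,d\rho+\int_{\DD_R}\varpi(r)\big(|\nabla\ep|^2-|\nabla Q|^2|\ep|^2\big)\\
&\ge(1-C\eta)\int_{\DD_R}\varpi(r)|\nabla\ep|^2-C\big(\eta R^{-2}+R^{-4}\big)\int_{\DD_R}|\ep|^2 .
\end{align*}
The proposition follows.
\end{proof}

\subsection{Energy functional}\label{s:fun}
For a Lipschitz vector field $X=X^t\partial_t+\sum_jX^j\partial_j$, set
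\[
e_X=\partial_t\ep\cdot X\ep+\frac12X^t\,\sN(\ep,\ep),\qquad
\beta_X=\frac12(\DV X)\,\sN(\ep,\ep)-\sum_{\mu\in\{t,1,2\}}\sN(X^\mu,\ep)\cdot\partial_\mu\ep .
\]
The usual multiplier identity reads
\begin{equation}\label{eq:mult}
\partial_te_X-\sum_j\partial_j\Big(\partial_j\ep\cdot X\ep-\frac12X^j\,\sN(\ep,\ep)\Big)=\beta_X+\Box\ep\cdot X\ep .
\end{equation}
In the cone $r\le t$, we consider the two model fields
\[
X_*=\tau^2S,\qquad X_k=\gamma_k^{-2}t^3A_k .
\]
From $\DV X_*=5\tau^2$, $\sN(\tau^2,\ep)=-2S\ep$ and \eqref{eq:N3}, we compute
\begin{equation}\label{eq:Xs}
e_{X_*}\ge\frac{\tau^2}2(t-r)|\partial\ep|^2,\qquad
\beta_{X_*}=2|S\ep|^2+\frac32\tau^2\sN(\ep,\ep)=\frac12|S\ep|^2+\frac32|H\ep|^2 .
\end{equation}
For the second field,
\begin{equation}\label{eq:Xk}
e_{X_k}=\frac{t^3}{2\gamma_k^2}\big(|A_k\ep|^2+|\nabla\ep|^2-|\ell_k\cdot\nabla\ep|^2\big),\qquad\beta_{X_k}=\frac3t\,e_{X_k}.
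\end{equation}
We glue these fields with logarithmic cut-offs. Let
\[
\theta_k=\min\Big(1,\ \alpha\log_+\frac{\sigma t}{|z_k|}\Big),\qquad
X=X_*+\sum_k\theta_k(X_k-X_*).
\]
Set $\delta=\sigma e^{-1/\alpha}$ and
\[
C_k(t)=\{x:|z_k|<\delta t\},\qquad\Omega(t)=\{r<t\}\setminus\textstyle\bigcup_kC_k(t).
\]
Then $X=X_k$ on $C_k$, and $X=X_*$ outside $\bigcup_kB_k$. The energy functional is
\[
\cH=\cH_1+\kappa\,t\cM,\qquad\cH_1=\int_{r<t}\Big(e_X-\frac12X^t\nu|\ep|^2\Big).
\]
To measure its variation, we introduce the density
\[
d=t|A_k\ep|\quad\mbox{on }C_k,\qquad d=\big(|S\ep|^2+|H\ep|^2\big)^{\frac12}\quad\mbox{on }\Omega,
\]
and the quantities
\begin{gather*}
\cD=\int_{r<t}d^2,\qquad
\cP_k=\int_{C_k}\Big(t^2\big(|\nabla\ep|^2-|\ell_k\cdot\nabla\ep|^2-\nu|\ep|^2\big)+\delta|\ep|^2\Big),\\
\cK=\cD+\sum_k\cP_k+\cM .
\end{gather*}
By the definitions of $S$ and $H$,
\begin{equation}\label{eq:d}
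t|\partial\ep|\lesssim d\lesssim t|\partial\ep|\quad\mbox{on }\Omega\cap\{r\le(1-\sigma)t\}.
\end{equation}

\subsection{Heuristics}\label{s:heur}
We solve the equation backward in time, so we want $\cH$ to be positive and almost increasing.

The fields $X_*$ and $X_k$ agree on the line $x=\ell_kt$, and both have a positive bulk term $\beta$. As in \cite{MM25}, a slow transition between them costs an error of relative size $\alpha$, whatever the speeds. The multiplier of \cite{MM25} also contains a term of order zero. Here such a term would not be tangent to the sphere, and it would produce contributions like $|\ep|^2|\partial\ep|^2$, which are not small without an $L^\infty$ estimate. The factor $\tau^2$ makes it unnecessary.

With a multiplier of order one, \eqref{eq:tan} removes the nonlinear term of \eqref{eq:ep} wherever $X\bU=0$. This is the case near each soliton. It is also the case near and outside the light cone, because the radiation has been put in the rotation $\cR$.

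Finally, $\cH_1$ does not see a displacement of $U_k$ along the family of harmonic maps. It does control $A_k\ep$, and we recover $\ep$ by integration in time; this is the role of $t\cM$. The integration loses a factor $t$, which the weight $t^3$ allows us to afford. In turn, this weight requires a source term smaller than $t^{-5/2}$ in $L^2$ near the solitons. Condition \eqref{eq:V2} ensures this.

\subsection{Coercivity of the energy}

\begin{lemma}\label{le:co}
For $\alpha$ small enough depending on $\kappa$, and $T_0$ large enough, the following hold on $I$.
\begin{itemize}
\item \emph{Near the solitons.} We have $\cP_k\ge0$ and
\begin{equation}\label{eq:core}
\int_{C_k}|\partial\ep|^2\lesssim t^{-2}\Big(\int_{C_k}d^2+\cP_k\Big)+\cM .
\end{equation}
\item \emph{Lower bound on $\cH$.}
\begin{equation}\label{eq:co}
\cH\gtrsim\kappa\,t\Big(\cM+\int_{r<(1-\sigma)t}|\partial\ep|^2\Big).
\end{equation}
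\end{itemize}
\end{lemma}

\begin{proof}
At fixed $t$, use $z=z_k$ as the variable on $C_k$. Then $C_k$ becomes $\DD_{\delta t}$, and
\[
\bU=Q_k(z),\qquad\nu=|\nabla Q_k(z)|^2,\qquad|\nabla\ep|^2-|\ell_k\cdot\nabla\ep|^2=|\nabla_z\ep|^2 .
\]
By \eqref{eq:BS}, Proposition \ref{pr:min} applies with $\eta=\delta^3$ and $R=\delta t$ when $T_0$ is large. It gives $\cP_k\ge0$. Estimate \eqref{eq:core} follows from $|\partial\ep|\lesssim|A_k\ep|+|\nabla_z\ep|$ and $|\nu|\lesssim1$.

By \eqref{eq:Xk}, the contribution of $C_k$ to $\cH_1$ is
\begin{equation}\label{eq:hk}
h_k=\frac t{2\gamma_k^2}\Big(\int_{C_k}d^2+\cP_k-\delta\int_{C_k}|\ep|^2\Big).
\end{equation}
On $\Omega$, the density $e_X$ is a convex combination of $e_{X_*}$ and the $e_{X_k}$. It is therefore nonnegative, and $e_X\gtrsim t^3|\partial\ep|^2$ for $r\le(1-\sigma)t$. Also $|X^t\nu|\lesssim_\alpha t^{-1}$ on $\Omega$, by \eqref{eq:near}. Hence
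\[
\cH\ge ct^3\int_{\Omega\cap\{r<(1-\sigma)t\}}|\partial\ep|^2+ct\sum_k\Big(\int_{C_k}d^2+\cP_k\Big)+\big(\kappa-\delta-C_\alpha t^{-2}\big)\,t\cM .
\]
With \eqref{eq:core}, this proves \eqref{eq:co} if $\delta\le\kappa/4$ and $T_0$ is large.
\end{proof}

\subsection{Variation of the energy}

\begin{lemma}\label{le:var}
One can fix $\kappa$, then $\alpha$, so that for $T_0$ large enough and all $t\in I$,
\[
\cH'\ge\frac\kappa4\,\cK-C_\alpha t^{-2}\log t .
\]
\end{lemma}

\begin{proof}
The field $X$ vanishes for $r=t$, so integrating \eqref{eq:mult} over $\{r<t\}$ produces no boundary term. Using \eqref{eq:ep} and \eqref{eq:tan}, we get $\cH_1'=g_1+g_2+g_3$, where
\[
g_1=\int_{r<t}\Big(\beta_X-\frac12\DV(\nu X)|\ep|^2\Big),\qquad
g_2=-\int_{r<t}\lambda\,\ep\cdot X\bU,\qquad
g_3=\int_{r<t}F\cdot X\ep .
\]

\emph{Estimate of $g_1$.}
On $C_k$ we have $A_k\nu=0$. By \eqref{eq:Xk}, the contribution of $C_k$ to $g_1$ is therefore $3h_k/t$, with $h_k$ given by \eqref{eq:hk}.

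The coefficients of $X_k-X_*$ are homogeneous cubic polynomials which vanish for $x=\ell_kt$. So $|X_k-X_*|\lesssim t^2|z_k|$ on $B_k$. Since $|\partial\theta_k|\lesssim\alpha|z_k|^{-1}$, we have on $B_k\setminus C_k$
\[
\beta_X=\theta_k\beta_{X_k}+(1-\theta_k)\beta_{X_*}+O\big(\alpha t^2|\partial\ep|^2\big).
\]
By \eqref{eq:Xs}, \eqref{eq:Xk} and \eqref{eq:d}, it follows that $\beta_X\gtrsim d^2$ on all of $\Omega$ when $\alpha$ is small. Moreover, $|\DV(\nu X)|\lesssim_\alpha t^{-2}$ on $\Omega$, by \eqref{eq:near}. Thus
\begin{equation}\label{eq:g1}
g_1\ge c\Big(\cD+\sum_k\cP_k\Big)-\big(2\delta+C_\alpha t^{-2}\big)\cM .
\end{equation}

\emph{Estimate of $g_2$.}
The function $X\bU$ vanishes on each $C_k$ and outside $\bigcup_kB_k$. On $B_k\setminus C_k$, we have $|X\bU|\lesssim_\alpha t$ and $|\lambda|\lesssim_\alpha|\partial\ep|^2+t^{-4}$. Using $|\ep|\le2$ and \eqref{eq:d},
\begin{equation}\label{eq:g2}
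|g_2|\lesssim_\alpha\sum_k\int_{B_k\setminus C_k}\big(t|\partial\ep|^2+t^{-3}|\ep|\big)\lesssim_\alpha t^{-1}\cK+t^{-2}\cK^{\frac12}.
\end{equation}

\emph{Estimate of $g_3$.}
On $B_k$ we have $|X\ep|\lesssim t^2d$ and $|A_k\ep|\lesssim t^{-1}d$. The function $t^{-1}\la z_k\ra|\partial\ep|$ is $O(t^{-1}d)$ on $B_k\setminus C_k$, and it is at most $2\delta|\partial\ep|$ on $C_k$ if $T_0\ge\delta^{-1}$. By \eqref{eq:F1} and \eqref{eq:core},
\begin{align*}
\|t^2F\|_{L^2(B_k)}&\lesssim t^{-1}\cD^{\frac12}+\delta\|\partial\ep\|_{L^2(C_k)}+t^{-1}\cM^{\frac12}+t^{-1}(\log t)^{\frac12}\\
&\lesssim\delta\,\cK^{\frac12}+t^{-1}(\log t)^{\frac12}.
\end{align*}
In the rest of the cone, $|X\ep|\le\tau^2d$. By \eqref{eq:N3} and the bounds \eqref{eq:V1} for $V$, we have $|S\cR|+|H\cR|\lesssim b$, and so $\tau^2|\sN(\cR,\ep)|\lesssim b\,d$. Since $\tau^2\le b^{-2}$, estimate \eqref{eq:F2} gives
\[
\tau^2|F|\lesssim b\,d+b^2|\ep|+b^3 .
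\]
Now $b\le t^{-1/2}$ and $\|b^3\|_{L^2}\lesssim t^{-1}$. Altogether,
\begin{equation}\label{eq:g3}
|g_3|\lesssim\big(\delta+t^{-\frac12}\big)\cK+t^{-1}(\log t)^{\frac12}\cK^{\frac12}.
\end{equation}

\emph{Variation of $t\cM$.}
Consider the field
\[
Y=S+\sum_k\theta_k(tA_k-S)=S-\sum_k\theta_k\,(x-\ell_kt)\cdot\nabla .
\]
It is tangent to the cone $r=t$, and it satisfies $Y^t=t$ and $|Y\ep|\lesssim d$. The $\theta_k$ have disjoint supports and $(x-\ell_kt)\cdot\nabla\theta_k\le0$, so $\DV Y\ge3-2\sum_k\theta_k\ge1$. Therefore
\begin{equation}\label{eq:hardy}
(t\cM)'=\int_{r<t}\DV\big(|\ep|^2Y\big)\ge\int_{r<t}\big(|\ep|^2+2\ep\cdot Y\ep\big)\ge\frac12\cM-C\cD .
\end{equation}

\emph{Conclusion.}
We fix $\kappa$ so small that $c-C\kappa\ge\kappa/2$, where $c$ and $C$ are the constants in \eqref{eq:g1} and \eqref{eq:hardy}. Then \eqref{eq:g1}--\eqref{eq:hardy} give
\[
\cH'\ge\Big(\frac\kappa2-C\delta-C_\alpha t^{-\frac12}\Big)\cK-C_\alpha t^{-1}(\log t)^{\frac12}\cK^{\frac12}.
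\]
We take $\alpha$, hence $\delta$, small and then $T_0$ large. Young's inequality finishes the proof.
\end{proof}

The parameters $\kappa$ and $\alpha$ are now fixed, and constants may depend on them.

\subsection{Energy near and outside the light cone}\label{s:ext}
Let $\psi$ be a smooth function of $r/t$ with values in $[0,1]$, equal to $0$ for $r\le(1-2\sigma)t$ and to $1$ for $r\ge(1-\sigma)t$. For $\Lambda>1$, set
\[
w=\exp\big(\Lambda\arctan(t-r)\big),\qquad\cE=\frac12\int\psi\,w\,|\partial\ep|^2 .
\]

\begin{lemma}\label{le:ext}
One can fix $\Lambda$ so that, for $T_0$ large enough and all $t\in I$,
\[
\big(t^{\frac12}\cE\big)'\ge-C_\Lambda\big(t^{-\frac32}+t^{-\frac52}\cK\big).
\]
\end{lemma}

\begin{proof}
On the support of $\psi$, we have $\bU=\bn$ and $\nu=0$. So $\Box\ep\cdot\partial_t\ep=F\cdot\partial_t\ep$ there, by \eqref{eq:tan} and \eqref{eq:ep}. We integrate \eqref{eq:mult} for the field $\psi w\,\partial_t$. There is no term at spatial infinity, because $\partial\ep\in C(I,L^2)$. The terms containing $\partial\psi=O(t^{-1})$ are estimated by \eqref{eq:d}. We obtain
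\[
\cE'\ge\int\psi\,w\Big(\frac\Lambda2\,\frac{|G\ep|^2}{\la t-r\ra^2}+F\cdot\partial_t\ep\Big)-C_\Lambda t^{-3}\cD .
\]
By \eqref{eq:F2}, \eqref{eq:N1} and \eqref{eq:V1},
\[
|F|\lesssim t^{-\frac12}\la t-r\ra^{-1}|G\ep|+t^{-\frac32}|\partial\ep|+b^4 .
\]
Hence, with $C$ independent of $\Lambda$,
\[
|F\cdot\partial_t\ep|\le\frac\Lambda2\,\frac{|G\ep|^2}{\la t-r\ra^2}+\frac Ct\Big(\frac1\Lambda+t^{-\frac12}\Big)|\partial\ep|^2+\Lambda t\,b^8 .
\]
Since $\int b^8\lesssim t^{-3}$, we get $\cE'\ge-\frac1{2t}\cE-C_\Lambda(t^{-2}+t^{-3}\cK)$ for $\Lambda$ and $T_0$ large.
\end{proof}

\section{Existence}

In this section we prove part (1) of Theorem \ref{th:1}. For each integer $n>T_0$, we solve \eqref{eq:WM} backward in time from the smooth finite energy data
\begin{equation}\label{eq:data}
(u_n,\partial_tu_n)(n)=\big(\cR\bU,\partial_t(\cR\bU)\big)(n).
\end{equation}

\begin{proposition}\label{pr:unif}
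There exist $T_0,C>0$ such that, for all $n>T_0$, the solution $u_n$ exists and is smooth on $[T_0,n]$, and satisfies \eqref{eq:main} on this interval.
\end{proposition}

\subsection{Cauchy theory}\label{s:cauchy}
We use the following small energy theorem. Part (a) is due to Tao \cite{Tao}. Parts (b) and (c) are the weak stability and the continuous dependence proved by Tataru \cite{Tat}. We write $\vec u=(u,\partial_tu)$.

\begin{proposition}[\cite{Tao,Tat}]\label{pr:TT}
There exist $\eta_*>0$ and $s\in(0,1)$ with the following properties. Fix $p\in\Sp$. Consider smooth data $(u_0,u_1)$ with $|u_0|=1$ and $u_0\cdot u_1=0$, equal to $(p,0)$ outside a given disk, and of energy at most $\eta_*$.
\begin{itemize}
\item[(a)] Such data generate a global smooth solution of \eqref{eq:WM}.
\item[(b)] Two such solutions satisfy
$\sup_t\|\vec u(t)-\vec u\,'(t)\|_{\dot H^s\times\dot H^{s-1}}\lesssim\|\vec u(0)-\vec u\,'(0)\|_{\dot H^s\times\dot H^{s-1}}$.
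\item[(c)] If a sequence of such data converges in $H^1_{\rm loc}\times L^2$, then the solutions converge in $H^1_{\rm loc}\times L^2_{\rm loc}$, uniformly on bounded time intervals.
\end{itemize}
\end{proposition}

We localize this result in the usual way. There is $\eta_{**}>0$ such that smooth data of energy at most $\eta_{**}$ on a disk of radius $2r_0$ agree, on the concentric disk of radius $r_0$, with smooth data of energy at most $\eta_*/2$ which are constant outside the concentric disk of radius $4r_0$. Indeed, choose an intermediate circle on which $\partial_\vartheta u_0$ is small in $L^2$, so that $u_0$ stays close to some $p\in\Sp$ on it. Outside this circle, interpolate linearly to $p$, smooth the junctions, and project on the sphere. Cut off $u_1$ inside the circle.

Smooth solutions are unique in domains of dependence. So (a) has the following consequence: if smooth data have energy at most $\eta_{**}$ on every disk of radius $2r_0$, then the solution exists and is smooth for a time $r_0/2$, in both directions. If the total energy is finite, the local energy identity shows that it is conserved and that $\partial u$ is continuous in $L^2$.

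\subsection{Closing the bootstrap estimate}
We prove Proposition \ref{pr:unif}. The data \eqref{eq:data} have bounded energy density, so $u_n$ exists for $t$ near $n$. The corresponding remainder satisfies $\ep(n)=\partial_t\ep(n)=0$. Let $T^*$ be the infimum of the times $T\ge T_0$ such that $u_n$ is smooth on $[T,n]$ and \eqref{eq:BS} holds on $[T,n]$.

Let $t\in(T^*,n]$. We integrate the inequality of Lemma \ref{le:var} on $[t,n]$ and use $\cH(n)=0$ and \eqref{eq:co}. This gives
\begin{equation}\label{eq:in}
t\cM(t)+t\int_{r<(1-\sigma)t}|\partial\ep(t)|^2+\int_t^n\cK\lesssim t^{-1}\log t .
\end{equation}
Next, Lemma \ref{le:ext} and $\cE(n)=0$ give $\cE(t)\lesssim t^{-1}$. Hence
\begin{equation}\label{eq:all}
\cM(t)\lesssim t^{-2}\log t,\qquad\|\partial\ep(t)\|_{L^2(\RR^2)}^2\lesssim t^{-1},
\end{equation}
with constants independent of $n$ and $T_0$. For $T_0$ large, the first bound implies $\cM\le\frac12t^{-1}$. Moreover, $|\partial u_n|\le C+|\partial\ep|$. So there is $r_0>0$ such that, for $T_0$ large,
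\begin{equation}\label{eq:nc}
\mbox{the energy of $\vec u_n(t)$ on any disk of radius $2r_0$ is at most $\eta_{**}$.}
\end{equation}
By \S\ref{s:cauchy}, $u_n$ extends smoothly below $T^*$. By continuity of $\cM$, we must have $T^*=T_0$, and \eqref{eq:all} and \eqref{eq:nc} hold on $[T_0,n]$.

We now check \eqref{eq:main}. We have $\partial u_n=\partial(\cR\bU)+\cR\,\partial\ep+(\partial\cR)\ep$. In view of Lemma \ref{le:app} and \eqref{eq:all}, only the last term remains to be estimated. Inside the cone, $\int_{r<t}|\partial\cR|^2|\ep|^2\lesssim t^{-1}\cM$. For $r>t$, we integrate $\partial_r\ep$ from a radius $r'\in(t-1,t)$ and average over $r'$. This gives
\[
\int_0^{2\pi}|\ep(t,re^{i\vartheta})|^2d\vartheta\lesssim t^{-1}\cM+\log\Big(\frac r{t-1}\Big)\|\nabla\ep\|_{L^2}^2\lesssim t^{-2}\la r-t\ra .
\]
Since $r|\partial\cR|^2\lesssim\la r-t\ra^{-3}$, we get $\int_{r>t}|\partial\cR|^2|\ep|^2\lesssim t^{-2}$. Proposition \ref{pr:unif} is proved.

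\subsection{End of the proof of Theorem \ref{th:1}}
The energies of the $u_n$ are uniformly bounded, and by \eqref{eq:WM}, $\partial_t^2u_n$ is bounded in $H^{-1}+L^1$. By the theorems of Rellich and Ascoli, there is a map $u:[T_0,+\infty)\times\RR^2\to\Sp$ such that, along a subsequence, $u_n\to u$ in $L^2_{\rm loc}$, locally uniformly in time, and
\begin{equation}\label{eq:weak}
\partial u_n(t_n)\rightharpoonup\partial u(t)\quad\mbox{in $L^2$ whenever }t_n\to t .
\end{equation}
In particular, $u$ satisfies \eqref{eq:main}. It remains to show that the convergence \eqref{eq:weak} is strong.

\smallskip
\emph{The limit conserves energy.}
Fix $t_0\ge T_0$ and $x_0\in\RR^2$. By \eqref{eq:nc}, we can extend the restriction of $\vec u_n(t_0)$ to $\{|x-x_0|<r_0\}$ as in \S\ref{s:cauchy}. We pass to a subsequence and apply rotations of the target which tend to the identity. We may then assume that the extensions equal the same $(p,0)$ outside a fixed disk, and that they converge weakly in $H^1_{\rm loc}\times L^2$. By compactness of the embedding, they converge strongly in $\dot H^s\times\dot H^{s-1}$.

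Their limit $(u_0,u_1)$ satisfies $|u_0|=1$ and $u_0\cdot u_1=0$, and has energy at most $\eta_*/2$. In dimension two, smooth $\Sp$-valued maps are dense in $H^1$ \cite{SU}. So $(u_0,u_1)$ is also the strong limit in $H^1_{\rm loc}\times L^2$ of a second sequence of data as in Proposition \ref{pr:TT}; the velocities are obtained by mollification and projection on the tangent plane.

By (c), the solutions issued from the second sequence converge strongly. By (b), the solutions issued from the first sequence have the same limit. By finite speed of propagation, this limit equals $u$ for $t\geq T_0$ and $|x-x_0|+|t-t_0|<r_0$. Thus $u$ is locally a strong limit of smooth solutions. Consequently, $\partial u$ is continuous in $L^2_{\rm loc}$ and
\[
\frac12\partial_t|\partial u|^2=\sum_j\partial_j(\partial_tu\cdot\partial_ju)
\]
in the sense of distributions. Since $\|\partial u(t)\|_{L^2}$ is bounded, testing with large cut-offs shows that it is constant.

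\smallskip
\emph{Strong convergence.}
The norms $\|\partial u_n\|_{L^2}$ and $\|\partial u\|_{L^2}$ do not depend on time. Both $u_n$ and $u$ satisfy \eqref{eq:main} at $t=n$, so these norms differ by $O(n^{-1/2})$. The convergence \eqref{eq:weak} is therefore strong, and $\partial u$ is continuous in $L^2$. Hence $\partial u_n\to\partial u$ in $L^2$, uniformly on compact time intervals, and $u$ is a finite energy wave map on $[T_0,+\infty)$. This completes the proof of Theorem \ref{th:1}.

\section{Balanced solitons of degree one}

We prove Corollary \ref{co:1}. By Theorem \ref{th:1}, it suffices to exhibit a balanced configuration with $P_k(x)=a_k/x$ and $a_k\neq0$. We first express the balance condition in the coordinate $\zeta$ of \eqref{eq:zeta}, in which $\ell_k=2\zeta_k/(1+|\zeta_k|^2)$.

\begin{lemma}\label{le:bal}
Assume that all the $P_k$ are rational functions of $x$. The configuration is balanced if and only if, for every $k$,
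\begin{equation}\label{eq:bal}
\sum_{m\ne k}\frac{a_m(1-|\zeta_m|^2)}{(\zeta_k-\zeta_m)^2}=0
\qquad\mbox{and}\qquad
\sum_{m\ne k}\frac{a_m(1-|\zeta_m|^2)}{(1-\zeta_m\bar\zeta_k)^2}=0 .
\end{equation}
\end{lemma}

\begin{proof}
We have $x=2\tau\zeta/(1-|\zeta|^2)$. The Lorentz boost of speed $\ell_m$ preserves $\tau$, replaces $x$ by $z_m$, and replaces $\zeta$ by $\mu_m=(\zeta-\zeta_m)/(1-\bar\zeta_m\zeta)$. Therefore
\[
W_m^0=\frac{a_m}{z_m}=\frac{a_m}{2\tau}\Big(\frac1{\mu_m}-\bar\mu_m\Big).
\]
As in the proof of Lemma \ref{le:dense}, $c_k=0$ if and only if the differential of $\sum_{m\ne k}a_m(\mu_m^{-1}-\bar\mu_m)$ vanishes at $\zeta=\zeta_k$. The derivatives of this function with respect to $\zeta$ and $\bar\zeta$ are, up to sign, the two sums in \eqref{eq:bal}.
\end{proof}

Let $K=19$ and $\omega=e^{2\pi i/19}$. For $s\in(0,1)$, take
\[
\zeta_m=\sqrt s\,\omega^m,\qquad a_m=\omega^{-3m}.
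\]
For every $k$, the two sums in \eqref{eq:bal} are nonzero multiples of $f(1)$ and $f(s)$ respectively, where
\[
f(s)=\sum_{m=1}^{18}\frac{\omega^{-3m}}{(1-s\omega^m)^2}.
\]
We recall the classical identity
\[
\sum_{m=1}^{K-1}\frac{\cos(2\pi lm/K)}{\sin^2(\pi m/K)}=\frac{K^2-1}3-2l(K-l),\qquad l=0,\dots,K .
\]
Since $(1-\omega^m)^2=-4\omega^m\sin^2(\pi m/19)$, the case $l=4$ gives
\[
f(1)=-\frac14\,(120-2\cdot4\cdot15)=0 .
\]
For $0\le s<1$, an expansion in powers of $s$ gives
\[
f(s)=19\sum_{l\ge0,\ l\equiv3\ (\mathrm{mod}\ 19)}(l+1)s^l-\frac1{(1-s)^2}.
\]
Thus $f(0)=-1$ and $f(\frac12)\ge\frac{19}2-4>0$, so $f$ vanishes at some $s\in(0,\frac12)$. For this value of $s$ the configuration is balanced, and Corollary \ref{co:1} follows.

\end{document}
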